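# Quantitative propagation of chaos for the Vlasov–Riesz–Fokker–Planck equation in the whole range of locally integrable forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish propagation of chaos in total variation for kinetic particles with velocity noise and an unregularized repulsive Riesz potential $|x|^{-s}$, on $\mathbb T^d$ and $\mathbb R^d$, for every $0<s<d-1$. This is the whole range in which the force is locally integrable, and it contains the Coulomb interaction in each dimension $d\ge3$. For product initial laws, the $k$-particle marginal converges at the rate $k^2N^{-\min\{1,(d-s-1)/(s+1)\}}$, with a logarithmic correction at $s=d/2-1$. The estimate holds on any finite interval on which the limiting field is bounded. Its exponent does not depend on the interval, and the initial density need not be smooth. We also derive the three-dimensional Vlasov–Poisson equation from Coulomb particles without cutoff when the diffusion coefficient satisfies $N^{-2/3}\ll\sigma\ll1$. The proof compares the particle law with that of a system from which a few particles have been detached.

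## 1. Introduction

This paper concerns the mean-field limit of kinetic particles that are driven by velocity noise and repel each other through a Riesz potential. The main result, Theorem 1.2, covers every locally integrable Riesz force and gives the same convergence exponent on all finite time intervals. Theorem 1.3 specializes it to three-dimensional Coulomb particles. Theorems 1.4 and 1.5 treat vanishing noise and forces of arbitrary sign.

### 1.1. The models

Let $d\ge2$, $0<s<d-1$, $c>0$ and $\mathcal D\in\{\mathbb T^d,\mathbb R^d\}$. The distance from $x\in\mathcal D$ to the origin is denoted by $|x|$. On $\mathbb R^d$, the repulsive Riesz potential is $\phi(x)=c|x|^{-s}$. On $\mathbb T^d$, it is any even function $\phi\ge0$, smooth off the origin, such that $\phi-c|x|^{-s}$ is smooth near the origin. In both cases the force $K=-\nabla\phi$ satisfies
$$|K(x)|\le A\,(1+|x|^{-s-1})\tag{1.1}$$
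for some constant $A$.

Given $\sigma>0$ and independent Brownian motions $B_i$, the particles evolve by
$$dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i,\qquad 1\le i\le N.\tag{1.2}$$
Their initial states have law $f_0^{\otimes N}$ and are independent of the noise. Well-posedness is recalled in Lemma 5.1. The expected limit is the Vlasov–Riesz–Fokker–Planck equation
$$\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=\sigma\Delta_vf,\qquad E_f=K*\rho_f,\qquad f(0)=f_0,\tag{1.3}$$
where $\rho_g=\int g\,dv$. For $\mathcal D=\mathbb R^3$ and $s=1$, this is the Vlasov–Poisson–Fokker–Planck (VPFP) equation.

**Notation.** The law of (1.2) is $F_N(t)$, with $k$-particle marginal $F_{N,k}(t)$. We write $z_i=(x_i,v_i)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The total variation distance between densities is their $L^1$ distance. For $\Lambda\ge1$, put
$$\varepsilon(\Lambda)=\begin{cases}\Lambda^{-1},&s<d/2-1,\\ \Lambda^{-1}\log(e\Lambda),&s=d/2-1,\\ \Lambda^{-(d-s-1)/(s+1)},&s>d/2-1,\end{cases}\qquad\varepsilon_N=\varepsilon(N).\tag{1.4}$$
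This function is nonincreasing, and $\varepsilon(\Lambda)\ge1/\Lambda$.

### 1.2. Main results

**Assumption 1.1 (Limiting solution).** For some $M>d$ and $C_0<\infty$, the probability density $f_0$ satisfies
$$f_0(x,v)\le C_0\langle v\rangle^{-M},\qquad\int\big(|v|^2+\log\langle x\rangle\big)f_0\le C_0.\tag{1.5}$$
Equation (1.3) has a nonnegative distributional solution $f\in C([0,T];L^1)$ with $\|E_f\|_{L^\infty((0,T)\times\mathcal D)}\le C_0$.

**Theorem 1.2.** *Let $0<s<d-1$ and $\sigma>0$, let $K$ be the repulsive Riesz force, and let Assumption 1.1 hold. Then, for all $1\le k\le N$,*
$$\sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\rm TV}\le C\,k^2\,\varepsilon_N.\tag{1.6}$$
*The constant depends only on $d,s,\phi,\sigma,T,M$ and $C_0$.*

**Remark 1.1.** Assumption 1.1 is weaker than the assumption on the limiting solution in [JW2]. It holds on a short interval for every datum satisfying (1.5), by the Picard iteration of Lemma 2.1. For the Coulomb interaction $s=d-2$, $d\ge3$, the rate is $\varepsilon_N=N^{-1/(d-1)}$.

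**Remark 1.2 (What is not proved).** A heuristic count of binary encounters suggests that the optimal rate is $N^{-1}$ for $s<(d-1)/2$, $N^{-1}\log N$ for $s=(d-1)/2$, and $N^{-(d-s-1)/s}$ for larger $s$. Theorem 1.2 attains this prediction only for $s<d/2-1$. We prove no lower bound, and we do not treat particles with $\sigma=0$.

**Theorem 1.3 (Three-dimensional VPFP).** *Let $\mathcal D=\mathbb R^3$, $s=1$ and $\sigma>0$. Suppose that $f_0$ satisfies (1.5) and has a finite velocity moment of some order greater than $6$. Let $f$ be the global solution of (1.3). For every finite $T$ there is $C_T$ such that*
$$\sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\rm TV}\le C_T\,k^2N^{-1/2},\qquad1\le k\le N.$$

**Theorem 1.4 (Vanishing noise).** *Let $0<s<d-1$ and let $K$ be the repulsive Riesz force. Let $f\in C_c^\infty([0,T]\times\mathcal D\times\mathbb R^d)$ be a nonnegative solution of unit mass of the Vlasov equation, that is, of (1.3) without diffusion. Let $F_N$ be the law of (1.2) with $N^{-2}\le\sigma\le1$. Then*
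$$\sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\rm TV}\le Ck\Big(\sigma+\sigma^{-1/2}\varepsilon(N\sqrt\sigma)\Big)^{1/2},\tag{1.7}$$
*with $C$ independent of $N$, $k$ and $\sigma$.*

For $\mathcal D=\mathbb R^3$ and $s=1$, every probability density $f_0\in C_c^\infty$ generates such a solution on every finite interval [Pf]. The right-hand side of (1.7) is then at most $Ck(\sigma^{1/2}+N^{-1/4}\sigma^{-3/8})$. Thus Coulomb particles without cutoff converge to the Vlasov–Poisson equation whenever $\sigma_N\to0$ and $N^{2/3}\sigma_N\to\infty$.

**Theorem 1.5 (Forces of arbitrary sign).** *Let $K$ be any measurable field satisfying (1.1), and let Assumption 1.1 hold with $\sigma>0$. Let $K_N\in C_b^\infty$ satisfy (1.1) and $\|K_N-K\|_1\le A/N$. Then the particle system with force $K_N$ satisfies*
$$\sup_{0\le t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_{\rm TV}\le Ck^2\varepsilon_N\sqrt{\log(e+\|K_N\|_\infty)},$$
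*with $C$ independent of $N$ and $k$.*

For Newtonian attraction in three dimensions, this gives convergence for every cutoff radius $r_N\le1/N$ with $\log(1/r_N)=o(N)$.

**Relation to previous work.** The theory for Lipschitz forces goes back to Braun and Hepp [BH], Dobrushin [Do] and, with noise, Sznitman [Sz]. Jabin and Wang [JaW] treated bounded forces. Lacker [La] obtained sharp bounds on the marginals under a functional inequality for the limiting law. The three-dimensional Coulomb force has been treated with a polynomial cutoff, without noise in [LP, FP] and with noise in [CCS, HLP].

Bresch, Jabin and Soler [BJS] used velocity diffusion to close weighted estimates on the BBGKY hierarchy. Feng and Wang [FW] applied these estimates to product data and obtained short-time convergence for repulsive Riesz potentials with $s<d/2$. In the same range, Jiang and Wu [JW1] proved a short-time rate.

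The closest result to ours is the subsequent theorem of Jiang and Wu [JW2, Theorem 1.2], valid on every finite interval. For $0<s<d/2$, $q\ge2$ and $q>d/(d-s-1)$, it bounds the left-hand side of (1.6) by
$$C_T^k\big(N^{-\gamma_T}+N^{-(d/s-2)}\big),\qquad\gamma_T=q^{-1}e^{-c_TT}.$$
Theorem 1.2 extends the range to $s<d-1$ and replaces $C_T^k$ by $Ck^2$. Its exponent is independent of $T$ and exceeds even the short-time exponent $1/q$ of [JW1]. We know of no earlier result without cutoff for $s\ge d/2$.

A second approach is the duality method of Bresch, Duerinckx and Jabin [BDJ] for locally square-integrable forces. Khoury and Jabin [KJ] obtained the rate $N^{-1/2}$ in that class, and $N^{-1}$ under further regularity. Duerinckx and Jabin [DJ] reached $K\in L^{2-\eta}_{\rm loc}$ for small $\eta$, with or without noise. Nam and Nguyen [NN] treated $s<(d-1)/2$ with noise $\sigma=N^{-\delta}$, $1/2<\delta<1$. The last two results give no rate for the marginals and exclude the three-dimensional Coulomb force. Within their ranges, they allow attractive forces without cutoff and, for $s>d/2-1$, weaker noise than Theorem 1.4.

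Several of our tools come from elsewhere. Comparing systems of $n$ and $n-1$ particles is the principle of the cavity method [Ta]. Jabir, Talay and Tomašević [JTT] detached finitely many particles on path space by a partial Girsanov transform; see also [To]. Fournier, Hauray and Mischler [FHM] used entropy dissipation to control a singular interaction. We absorb velocity derivatives by the diffusion as in [BJS], and we measure errors by Le Cam's divergence [LC].

**Decoupled systems and proof strategy.** Let $F^n$ be the law of $n\le N$ particles with the same coupling constant $1/N$. We compare $F^n$ with
$$R=f^{\otimes k}\otimes F^{n-k}.$$
Under $R$, the first $k$ particles are detached and have exactly the law $f$. A singular force involving one of them can therefore be integrated against the bounded density $\rho_f$. No pointwise or $L^q$ bound on the marginals of $F^n$ is needed.

1. *The source.* The density $R$ solves the $n$-particle equation up to a source. Forces of moderate size are absorbed by the diffusion. Large forces are estimated in $L^1$ through the Fisher information of $F^{n-k}$ (Lemmas 2.2 and 3.1).
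2. *An energy inequality.* The divergence $\int(F^n-R)^2/(F^n+R)$ is controlled by $\varepsilon_N$ and the past fluctuations of the empirical field (Lemma 3.2).
3. *The field.* By exchangeability, these fluctuations are bounded linearly by the same divergence. Gronwall's inequality then closes the estimate with no loss in the exponent (Lemmas 3.3 and 3.4).
4. *The marginals.* The first-order error largely cancels when the other particles are integrated out. The marginal error is therefore of the size of the divergence, and not of its square root (Proposition 4.1).

Section 2 contains the a priori estimates and Section 3 the comparison with $R$. The theorems are proved in Section 4, using the approximations constructed in Section 5.

## 2. Auxiliary equations and a priori estimates

### 2.1. The linear equation

Let $\sigma>0$, let $E(t,x)$ be a bounded measurable field, and consider
$$\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=\sigma\Delta_vg.\tag{2.1}$$
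Put $\|g\|_*=\|g\|_1+\|\langle v\rangle^Mg\|_\infty$.

**Lemma 2.1.** *For $g_0\in L^1$, equation (2.1) has a unique solution in $C([0,T];L^1)$, which depends continuously on $(g_0,E)\in L^1\times L^\infty$. It satisfies*
$$\|g(t)\|_*+\sqrt t\,\|\nabla_vg(t)\|_*\le C\|g_0\|_*.\tag{2.2}$$
*If $E\in C([0,T];C_b^\infty)$ and $\varphi$ solves*
$$\partial_t\varphi+\sum_{j=1}^k\big(v_j\cdot\nabla_{x_j}+E(t,x_j)\cdot\nabla_{v_j}+\sigma\Delta_{v_j}\big)\varphi=0\tag{2.3}$$
*on $[0,t_*]\subset[0,T]$, with $\varphi(t_*)\in C_c^\infty$ and $|\varphi(t_*)|\le1$, then*
$$|\varphi|\le1,\qquad|\nabla_{v_j}\varphi(t)|\le C(t_*-t)^{-1/2}.\tag{2.4}$$
*The constants depend only on $d,M,\sigma,T$ and $\|E\|_\infty$.*

*Proof.* For $E=0$, the semigroup is $P_tg(x,v)=\mathbb E\,g(x-tv+\xi,v+\zeta)$. Here $(t^{-3/2}\xi,t^{-1/2}\zeta)$ is a nondegenerate Gaussian vector whose law does not depend on $t$. Gaussian integration by parts writes each of $\nabla_vP_tg$ and $P_t\nabla_vg$ as
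$$t^{-1/2}\,\mathbb E\big[g(x-tv+\xi,v+\zeta)\,\Xi\big],$$
with $\Xi$ Gaussian of fixed law. Hence $P_t$, $\sqrt t\,\nabla_vP_t$ and $\sqrt t\,P_t\nabla_v$ are bounded, uniformly for $t\le T$, in $L^1$, in $L^\infty$ and for $\|\cdot\|_*$.

A distributional solution in $C([0,T];L^1)$ satisfies
$$g(t)=P_tg_0-\int_0^tP_{t-\tau}\nabla_v\cdot(Eg)(\tau)\,d\tau.$$
Picard iteration gives existence, uniqueness and continuous dependence. Written with $E\cdot\nabla_vg$, the iteration is also a contraction for the norm $\sup_te^{-Lt}(\|g\|_*+\sqrt t\|\nabla_vg\|_*)$ when $L$ is large. This proves (2.2), and the same argument applies in $L^\infty$.

For $k=1$, the substitution $(t,v)\mapsto(t_*-t,-v)$ turns (2.3) into an equation of the form (2.1), which gives (2.4). For general $k$, the propagator is a tensor product of $L^\infty$ contractions, and we apply the $j$-th factor last. ∎

### 2.2. The regularized setting

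Until the end of Section 4.1, we fix $N$ and assume the following.

- **(S1)** The force $K\in C_b^\infty$ satisfies (1.1), and $f_0\in C_c^\infty$ is a probability density satisfying (1.5).
- **(S2)** The density $f$ solves (2.1) with datum $f_0$ and a field $E\in C([0,T];C_b^\infty)$ with $\|E\|_\infty\le C_0$.
- **(S3)** With $\rho=\rho_f$, we have $\|E-K*\rho\|_\infty\le C_0/N$.

Constants never depend on $N,n,k$, on $\|K\|_\infty$, or on derivatives of $K,E,f_0$, unless the dependence is displayed.

For $1\le n\le N$, let $F^n$ solve $\mathcal L_nF^n=0$ with datum $f_0^{\otimes n}$, where
$$\mathcal L_n=\partial_t+\sum_{i=1}^n\Big(v_i\cdot\nabla_{x_i}+\frac1N\sum_{j\le n,\ j\ne i}K(x_i-x_j)\cdot\nabla_{v_i}-\sigma\Delta_{v_i}\Big).$$
Set $F^0=1$. The densities $F^n$ are symmetric, and $F^N=F_N$. Both $f$ and $F^n$, $n\ge1$, are nonnegative and $C^1$ in time with values in the Schwartz class.

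Let $\mathcal W$ be the set of functions $m\ge0$ on $\mathcal D$ with $\|m\|_1\le1$ and $\|m\|_\infty\le1$. Since $M>d$, estimate (2.2) gives
$$C^{-1}\rho(t)\in\mathcal W,\qquad C^{-1}\sqrt t\int|\nabla_vf(t)|\,dv\in\mathcal W.\tag{2.5}$$

For $m\in\mathcal W$, $y\in\mathcal D$ and $\Lambda\ge1$, we have
$$\int|K(x-y)|\,m(x)\,dx\le C,\qquad\int\min\Big\{|K|,\frac{|K|^2}\Lambda\Big\}(x-y)\,m(x)\,dx\le C\varepsilon(\Lambda),\tag{2.6}$$
and likewise with $y-x$ in place of $x-y$. The first bound follows from $s+1<d$. In the second, the region $|x-y|\ge1$ contributes at most $C/\Lambda$. With $r_\Lambda=\Lambda^{-1/(s+1)}$, the rest is at most
$$C\int_0^{r_\Lambda}r^{d-s-2}\,dr+\frac C\Lambda\int_{r_\Lambda}^1r^{d-2s-3}\,dr\le C\varepsilon(\Lambda).$$

### 2.3. An entropy estimate

Define
$$I_n(t)=\frac1N\sum_{i=1}^n\|\nabla_{v_i}F^n(t)\|_1,\qquad\mathcal I=\max_{0\le n\le N}\int_0^TI_n(t)\,dt.$$

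**Lemma 2.2.** *Under (S1), we have $\mathcal I\le C\sigma^{-1/2}\sqrt{\log(e+\|K\|_\infty)}$. If moreover $K=-\nabla\psi$, where $\psi$ is even and $0\le\psi\le\phi$, then $\mathcal I\le C\sigma^{-1/2}$. The constants depend on $\sigma$ only through an upper bound.*

*Proof.* The transport part of $\mathcal L_n$ is divergence free, so
$$\sigma\int_0^T\!\!\int\sum_i\frac{|\nabla_{v_i}F^n|^2}{F^n}\le\int F^n(0)\log F^n(0)-\int F^n(T)\log F^n(T).$$
The first integral on the right is at most $n\log C_0$. For the second, use the nonnegativity of relative entropy with respect to the tensor power of the normalized density $\langle x\rangle^{-d-1}\langle v\rangle^{-d-1}$. The right-hand side is then at most
$$Cn\big(1+\mathbb E\log\langle X_1(T)\rangle+\mathbb E\log\langle V_1(T)\rangle\big).$$
Put $\ell=1+\sup_{t\le T}\mathbb E|V_1(t)|$. By (1.5), the inequality $\langle x+y\rangle\le\langle x\rangle(1+|y|)$ and Jensen's inequality, this expression is at most $Cn(1+\log\ell)$. The Cauchy–Schwarz inequality gives
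$$\int_0^TI_n\,dt\le C\sigma^{-1/2}(1+\log\ell)^{1/2}.$$

In general, $\ell\le C(1+\|K\|_\infty)$. If $K=-\nabla\psi$, the energy $H=\frac12\sum_i|V_i|^2+\frac1N\sum_{i<j}\psi(X_i-X_j)$ satisfies
$$dH=(nd\sigma)\,dt+\sqrt{2\sigma}\sum_iV_i\cdot dB_i.\tag{2.7}$$
Since $\rho_{f_0}$ is bounded and $\psi\le\phi$, we have $\mathbb EH(0)\le Cn$. As $\psi\ge0$, exchangeability gives $\mathbb E|V_1(t)|^2\le C$, and hence $\ell\le C$. ∎

## 3. Comparison with a decoupled system

Fix $1\le k\le n\le N$, and write $F=F^n$, $\mathcal L=\mathcal L_n$ and
$$R=f^{\otimes k}(z_1,\dots,z_k)\,F^{n-k}(z_{k+1},\dots,z_n).$$
The two densities agree at $t=0$. Their discrepancy is measured by
$$Y_{n,k}(t)=\int\frac{(F-R)^2}{F+R},$$
where the integrand is zero when $F+R=0$. The Cauchy–Schwarz inequality gives $\|F-R\|_1^2\le2Y_{n,k}$.

### 3.1. The source term

Set
$$b(x)=\frac1N\sum_{i=k+1}^nK(x-x_i)-E(t,x),\qquad c_i=\frac1N\sum_{j\le k,\ j\ne i}K(x_i-x_j).$$
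The equations for $f$ and $F^{n-k}$ give
$$S:=\mathcal LR=\sum_{j=1}^kb(x_j)\cdot\nabla_{v_j}R+\sum_{i=1}^nc_i\cdot\nabla_{v_i}R.\tag{3.1}$$

**Lemma 3.1.** *Let $\Lambda\ge1$. Split $K=K'+K''$ with $K'=K\mathbf 1_{\{|K|\le\Lambda\}}$, and split $c_i=c_i'+c_i''$ accordingly. Then*
$$\int R\sum_{i=1}^n|c_i'|^2\le Ck^2\frac\Lambda N\,\varepsilon(\Lambda),\tag{3.2}$$
$$\sum_{i=1}^n\|c_i''\cdot\nabla_{v_i}R\|_1\le Ck\,\varepsilon(\Lambda)\big(\|\nabla_vf\|_1+I_{n-k}\big).\tag{3.3}$$

*Proof.* Each term of $c_i$ involves a detached particle $j\ne i$. Both $R$ and $\nabla_{v_i}R$ contain $f(z_j)$ as a factor. Integrating first in $z_j$ and using (2.6) and the bound on $\rho$, we get
$$\int R\,|K'(x_i-x_j)|^2\le C\Lambda\varepsilon(\Lambda),\qquad\int|K''(x_i-x_j)|\,|\nabla_{v_i}R|\le C\varepsilon(\Lambda)\|\nabla_{v_i}R\|_1.$$
Now sum over $i$ and $j$, using $|c_i'|^2\le kN^{-2}\sum_j|K'(x_i-x_j)|^2$. ∎

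To measure $b$, we use the convex function $\theta(y)=\sqrt{1+|y|^2}-1$. Its gradient is $1$-Lipschitz and bounded by $1$, and
$$\min\{|y|,|y|^2\}\le3\theta(y),\qquad|\nabla\theta(y)|^2\le2\theta(y),\qquad\theta(y)\le y\cdot\nabla\theta(y).$$
For $0\le n\le N$, define
$$b_n(x)=\frac1N\sum_{i=1}^nK(x-x_i)-E(t,x),\qquad\mathcal B_n(t)=\sup_{m\in\mathcal W}\ \mathbb E_{F^n(t)}\int\theta(b_n(x))\,m(x)\,dx.\tag{3.4}$$
The function $\mathcal B_n$ is lower semicontinuous, and $\mathcal B_n\le C$ by (2.6). Under $R$, the field $b$ is independent of $z_1,\dots,z_k$ and has the law of $b_{n-k}$.

Take $\Lambda=N$ and split $b=b'+b''$ with $b'=b\mathbf 1_{\{|b|\le1\}}$. Put $a_j=b'(x_j)+c_j'$ for $j\le k$, and $a_i=c_i'$ for $i>k$. Then
$$S=a\cdot\nabla_VR+S'',$$
where $\nabla_V$ is the gradient in all velocities and $S''$ collects the terms containing $b''$ or $c_i''$. By (2.5) and (3.4), for $j\le k$,
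$$\int R\,|b'(x_j)|^2+\|b''(x_j)\cdot\nabla_{v_j}R\|_1\le Ct^{-1/2}\mathcal B_{n-k}(t).$$
Together with Lemma 3.1, this yields
$$\int R|a|^2+\|S''\|_1\le Q(t):=Ct^{-1/2}\big(k\mathcal B_{n-k}(t)+k^2\varepsilon_N\big)+Ck\,\varepsilon_NI_{n-k}(t).\tag{3.5}$$

### 3.2. An energy inequality

For $\delta>0$, put
$$W=F+R+\delta,\qquad h=\frac{F-R}W.$$
Then $|h|\le1$, and $h$ belongs to the Schwartz class, which justifies the integrations by parts below. As $\delta\downarrow0$, the integral $\int h^2W$ increases to $Y_{n,k}$.

We have $\mathcal LW=S$ and $\mathcal L(hW)=-S$. The chain rule for $(u,w)\mapsto u^2/w$ therefore gives
$$\mathcal L(h^2W)=-(2h+h^2)S-2\sigma|\nabla_Vh|^2W.\tag{3.6}$$
Consider any decomposition $S=a\cdot\nabla_VR+S''$ with $a$ bounded and independent of the velocities. Since $R\le W$,
$$-\int(2h+h^2)\,a\cdot\nabla_VR=\int(2+2h)R\,a\cdot\nabla_Vh\le\sigma\int|\nabla_Vh|^2W+\frac4\sigma\int R|a|^2.$$
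Integrating (3.6), we obtain
$$\frac d{dt}\int h^2W+\sigma\int|\nabla_Vh|^2W\le\frac4\sigma\int R|a|^2+3\int|h|\,|S''|.\tag{3.7}$$
Since $h(0)=0$, inserting (3.5) proves the following.

**Lemma 3.2.** *For $t\le T$, and uniformly in $\delta$,*
$$Y_{n,k}(t)+\int_0^t\!\!\int|\nabla_Vh|^2W\le C\int_0^tQ(\tau)\,d\tau.$$

### 3.3. Fluctuations of the field

The next two lemmas use only (1.1), (S3), the symmetry of $F^n$ and the bound on $\rho$. In particular, they introduce no further dependence on $\sigma$.

**Lemma 3.3.** *For $1\le n\le N$ and each $t\le T$,*
$$\mathcal B_n\le\frac16\mathcal B_{n-1}+C\Big(Y_{n,1}+\varepsilon_N+\frac{(N-n)^2}{N^2}\Big).$$

*Proof.* Take $k=1$, fix $m\in\mathcal W$, and put $\overline K(x,y)=K(x-y)-(K*\rho)(x)$. By (S3) and (2.6),
$$b_n(x)=\frac1N\sum_{i=1}^n\overline K(x,x_i)+r(x),\qquad\|r\|_\infty\le C\,\frac{N-n+1}N.$$
We have $\theta(b_n)\le\nabla\theta(b_n)\cdot b_n$ and $|\nabla\theta(b_n)\cdot r|\le\frac12\theta(b_n)+|r|^2$. By exchangeability,
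$$\frac12\,\mathbb E_F\int\theta(b_n)\,m\,dx\le\frac nN\,\mathbb E_F\int\nabla\theta(b_n(x))\cdot\overline K(x,x_1)\,m(x)\,dx+\|r\|_\infty^2.\tag{3.8}$$

The field $b(x)=b_n(x)-N^{-1}K(x-x_1)$ does not depend on $z_1$, and
$$|\nabla\theta(b_n(x))-\nabla\theta(b(x))|\le\min\{2,|K(x-x_1)|/N\}.$$
By (2.6), replacing $b_n$ by $b$ in the last integral of (3.8) changes it by at most $C\varepsilon_N$, for every configuration. It remains to estimate $\mathbb E_F\Phi$, where
$$\Phi=\int\nabla\theta(b(x))\cdot\overline K(x,x_1)\,m(x)\,dx.$$

By (2.6), $|\Phi|\le C$. Since $\int\overline K(x,x_1)\rho(x_1)\,dx_1=0$, we have $\mathbb E_R\Phi=0$. The Cauchy–Schwarz inequality for the measure $|\overline K(x,x_1)|m(x)\,dx$ gives
$$\Phi^2\le C\int|\overline K(x,x_1)|\,\theta(b(x))\,m(x)\,dx.$$
Integrate this against $R$, first in $z_1$. Since $\sup_x\int|\overline K(x,x_1)|\rho(x_1)\,dx_1\le C$, we find $\mathbb E_R\Phi^2\le C\mathcal B_{n-1}$.

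Finally, let $h_0=(F-R)/(F+R)$, with $h_0=0$ where $F+R=0$. Then $F-R=2h_0R+h_0^2(F+R)$, so
$$|\mathbb E_F\Phi|=\Big|\int\Phi\,(F-R)\Big|\le C\sqrt{Y_{n,1}\mathcal B_{n-1}}+CY_{n,1}.$$
Insert this in (3.8), apply Young's inequality, and take the supremum over $m$. ∎

**Lemma 3.4.** *Let $\lambda\ge\varepsilon_N$ and $\lambda_n=\lambda+(N-n)^2/N^2$. Suppose that, for all $1\le n\le N$ and $t\le T$,*
$$Y_{n,1}(t)\le C\lambda+C\int_0^t\tau^{-1/2}\mathcal B_{n-1}(\tau)\,d\tau.\tag{3.9}$$
*Then, on $[0,T]$, we have $\mathcal B_n\le C\lambda_n$ for $0\le n\le N$ and $Y_{n,1}\le C\lambda_n$ for $1\le n\le N$.*

*Proof.* Since $\lambda\ge1/N$, we have $\lambda_{n-1}\le\lambda_n+2/N\le3\lambda_n$. Also $\mathcal B_0\le C\lambda_0$. By Lemma 3.3 and (3.9), the bounded function $\beta(t)=\max_{0\le n\le N}\mathcal B_n(t)/\lambda_n$ satisfies
$$\beta(t)\le\tfrac12\beta(t)+C+C\int_0^t\tau^{-1/2}\beta(\tau)\,d\tau.$$
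Gronwall's inequality gives $\beta\le C$. The bound on $Y_{n,1}$ then follows from (3.9). ∎

## 4. Propagation of chaos on a fixed time interval

### 4.1. Estimates for the marginals

**Proposition 4.1.** *Under (S1)–(S3), for $1\le k\le N$,*
$$\sup_{t\le T}\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le Ck^2\lambda,\qquad\lambda=\varepsilon_N(1+\mathcal I).$$

*Proof.* We may assume $k^2\le N$, since otherwise $k^2\lambda\ge1$. Let $k\le n\le N$, and let $F^n_k$ be the $k$-particle marginal of $F^n$. Put
$$\mu_n=\lambda+\frac{N-n}N,\qquad e_n(t)=\|F_1^n(t)-f_t\|_1,\qquad e_0=0.$$

*Step 1. Quadratic terms.* Lemma 3.2 with $k=1$ gives (3.9). Lemma 3.4 and $k^2\le N$ then give $\mathcal B_{n-k}\le C\lambda_{n-k}\le C\mu_n$. Returning to (3.5) and Lemma 3.2, we get
$$\int_0^TQ\,dt+\sup_{t\le T}Y_{n,k}+\int_0^T\!\!\int|\nabla_Vh|^2W\le Ck^2\mu_n.\tag{4.1}$$

For $j\le k$, let $\bar c_j=N^{-1}\sum_{l\le k,\,l\ne j}|K(x_j-x_l)|$. By (2.6), $\int R\,\bar c_j\le Ck/N$. Since $|h|\le1$, we have $|h||b|\le h^2/k+k\min\{|b|,|b|^2\}$. Hence, for all $t\le T$,
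$$\Theta(t):=\sum_{j=1}^k\int R\,|h|\big(|b(x_j)|+\bar c_j\big)\le Y_{n,k}+Ck^2\mathcal B_{n-k}+\frac{Ck^2}N\le Ck^2\mu_n.\tag{4.2}$$

*Step 2. Duality.* Fix $t_*\le T$, and let $\varphi(t,z_1,\dots,z_k)$ be as in (2.3)–(2.4). Write $\gamma(t)=C(t_*-t)^{-1/2}$ for its gradient bound. Put
$$G=hW-h^2W=h\,(2R+\delta).$$
Then $G(0)=0$, and $F-R=G+h^2W$. By (3.6),
$$\mathcal LG=-S+(2h+h^2)S+2\sigma|\nabla_Vh|^2W.$$
Using (2.3), we obtain $\frac d{dt}\int\varphi G=T_1+T_2+T_3$, where
$$T_1=-\int\varphi S,\qquad T_2=\int\varphi\,(2h+h^2)S+2\sigma\int\varphi|\nabla_Vh|^2W,$$
$$T_3=\sum_{j=1}^k\int G\,\big(b(x_j)+c_j\big)\cdot\nabla_{v_j}\varphi.$$

*Step 3. The term $T_1$.* The function $\varphi$ does not depend on $z_i$ for $i>k$. Integrating by parts in (3.1) and then integrating out these variables gives
$$T_1=\sum_{j=1}^k\int f^{\otimes k}\big(\bar b(x_j)+c_j\big)\cdot\nabla_{v_j}\varphi,\qquad\bar b=\frac{n-k}N\,K*\rho_{F_1^{n-k}}-E.$$
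The convolution term is absent when $n=k$. By (2.6) and (S3),
$$\int\rho\,|\bar b|\le Ce_{n-k}+C\,\frac{N-n+k}N.$$
Therefore $|T_1|\le C\gamma\,(ke_{n-k}+k^2\mu_n)$.

*Step 4. The terms $T_2$ and $T_3$.* Use the decomposition of $S$ in (3.5). We have
$$\int\varphi(2h+h^2)\,a\cdot\nabla_VR=-\int R\,\varphi\,(2+2h)\,a\cdot\nabla_Vh-\sum_{j=1}^k\int R\,(2h+h^2)\,a_j\cdot\nabla_{v_j}\varphi.$$
Since $|a_j|\le|b(x_j)|+\bar c_j$ for $j\le k$, it follows that
$$|T_2|\le C\int|\nabla_Vh|^2W+CQ+3\gamma\Theta.$$
In $T_3$, the part $2hR$ of $G$ contributes at most $2\gamma\Theta$. The remaining part satisfies $\delta|h|\le\min\{\delta,F+R\}$. Since $b$ and $c_j$ are bounded in the regularized setting, its time-integrated contribution vanishes as $\delta\downarrow0$ by dominated convergence.

*Step 5. Conclusion.* Integrate over $[0,t_*]$, apply (4.1) and (4.2), and let $\delta\downarrow0$. Taking the supremum over the terminal datum gives
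$$\|F_k^n(t_*)-f_{t_*}^{\otimes k}\|_1\le Ck^2\mu_n+Ck\int_0^{t_*}(t_*-t)^{-1/2}e_{n-k}(t)\,dt.\tag{4.3}$$
First take $k=1$. Since $\mu_{n-1}\le2\mu_n$, the bounded function $\bar e=\max_ne_n/\mu_n$ satisfies
$$\bar e(t_*)\le C+C\int_0^{t_*}(t_*-t)^{-1/2}\bar e(t)\,dt.$$
Iterating once and applying Gronwall's inequality gives $e_n\le C\mu_n$. In particular, $e_{N-k}\le Ck\lambda$. Now use (4.3) with $n=N$. ∎

### 4.2. Vanishing noise

**Proposition 4.2.** *Let $f$ and $\sigma$ be as in Theorem 1.4, and let $E=E_f$. Let the particles interact through a force $-\nabla\psi\in C_b^\infty$ satisfying (1.1) and (S3), where $\psi$ is even and $0\le\psi\le\phi$. Then (1.7) holds, with a constant independent of $\psi$.*

*Proof.* Take $k=1$ in Section 3. The density $\rho$ is bounded, so Lemmas 3.1, 3.3 and 3.4 remain valid. Since $f$ solves the equation without diffusion, (3.1) becomes
$$S=b(x_1)\cdot\nabla_{v_1}R+\sum_{i=2}^nc_i\cdot\nabla_{v_i}R-\sigma\Delta_{v_1}R.$$
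Apply (3.7) with $a_i=c_i'$ and $\Lambda=N\sqrt\sigma$, placing all other terms in $S''$.

Since $f\ge0$, Taylor's formula gives $|\nabla_vf|^2\le2\|D_v^2f\|_\infty f$. Thus $|\nabla_vf|^2/f$, defined as zero where $f=0$, is bounded and compactly supported. We also have
$$|h||b||\nabla_vf|\le h^2f+\min\{|b|,|b|^2\}\Big(|\nabla_vf|+\frac{|\nabla_vf|^2}f\Big).$$
Consequently,
$$\int|h|\,|b(x_1)|\,|\nabla_{v_1}R|\le\int h^2W+C\mathcal B_{n-1},$$
with $C$ independent of $\sigma$. Lemma 3.1 and (3.7) now give
$$\frac d{dt}\int h^2W\le3\int h^2W+C\mathcal B_{n-1}+C\sigma+C\varepsilon(\Lambda)\big(\sigma^{-1/2}+I_{n-1}\big).$$
By Lemma 2.2 and Gronwall's inequality, (3.9) holds with
$$\lambda=\sigma+\sigma^{-1/2}\varepsilon(N\sqrt\sigma)\ge\varepsilon_N.$$
Lemma 3.4 gives $Y_{n,1}\le C\lambda_n$. Detaching one particle at a time, we obtain
$$\|F_{N,k}-f^{\otimes k}\|_1\le\sum_{j=0}^{k-1}\|F^{N-j}-f\otimes F^{N-j-1}\|_1\le Ck\Big(\lambda+\frac{k^2}{N^2}\Big)^{1/2}.$$
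If $k^2\le N$, then $k^2/N^2\le\lambda$ and (1.7) follows. Otherwise $k\sqrt\lambda\ge1$ and (1.7) is trivial. ∎

### 4.3. Comparison with the original dynamics

*Proof of Theorem 1.2.* Fix $N$. Take $K_\eta=-\nabla\phi_\eta$ from Lemma 5.1, and $f_0^\eta,E^\eta,f^\eta$ from Lemma 5.2. For small $\eta$, they satisfy (S1)–(S3) with constants independent of $N$ and $\eta$. Lemma 2.2 gives $\mathcal I\le C$, so Proposition 4.1 proves (1.6) for the regularized system and $f^\eta$.

By Lemma 5.1 and contraction of total variation, the regularized particle law differs from $F_N(t)$ by at most $N\|f_0^\eta-f_0\|_1+o(1)$, uniformly on $[0,T]$. Moreover, $f^\eta\to f$ in $C([0,T];L^1)$. Let $\eta\downarrow0$. ∎

*Proof of Theorem 1.3.* We use Bouchut's theorem [Bo]. For nonnegative $f_0\in L^1\cap L^\infty(\mathbb R^6)$ with a finite velocity moment of order greater than $6$, it provides a global solution $f\in C([0,\infty);L^1)$ whose field is bounded on every finite interval. Thus Assumption 1.1 holds for each $T$. For $d=3$ and $s=1$, we have $\varepsilon_N=N^{-1/2}$. ∎

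*Proof of Theorem 1.4.* Since $\|(K_\eta-K)*\rho_f\|_\infty\le C\|K_\eta-K\|_1$, Proposition 4.2 applies with $\psi=\phi_\eta$ for small $\eta$. Let $\eta\downarrow0$ at fixed $N$ and $\sigma$, using Lemma 5.1. ∎

*Proof of Theorem 1.5.* Argue as for Theorem 1.2, keeping the force $K_N$ fixed. Lemma 5.2 gives (S3) for small $\eta$, and the first bound in Lemma 2.2 controls $\mathcal I$. ∎

## 5. Particle dynamics and force regularization

Choose a smooth function $\chi$ on $[0,\infty)$ with $0\le\chi'\le1$, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. Put
$$\phi_\eta=\eta^{-1}\chi(\eta\phi),\qquad K_\eta=-\nabla\phi_\eta=\chi'(\eta\phi)K.$$
Then $\phi_\eta$ is even, $0\le\phi_\eta\le\phi$, $K_\eta\in C_b^\infty$, $|K_\eta|\le|K|$, and $\|K_\eta-K\|_1\to0$. The next lemma is the usual energy argument; compare [JW2, Section 5].

**Lemma 5.1.** *If $f_0$ satisfies (1.5), the repulsive system (1.2) has a unique global strong solution without collisions. At fixed $N$, the law of the system with force $K_\eta$ and the same initial law converges to $F_N(t)$ in total variation, uniformly on $[0,T]$.*

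*Proof.* By (2.7), the energy $H$ of the regularized system is a nonnegative submartingale with $\mathbb EH(T)\le CN$, uniformly in $\eta$. Doob's inequality gives
$$\mathbb P\Big(\sup_{t\le T}H(t)\ge\frac1{N\eta}\Big)\le CN^2\eta.$$
Outside this event, $\phi(X_i-X_j)<1/\eta$ for all $i\ne j$ and $t\le T$, so the regularized trajectory solves (1.2). The coefficients of (1.2) are locally Lipschitz away from collisions. Its maximal solution therefore exists on $[0,T]$ and equals the regularized one with probability at least $1-CN^2\eta$. Let $\eta\downarrow0$. ∎

**Lemma 5.2.** *Let $K$ satisfy (1.1), and let Assumption 1.1 hold. There are probability densities $f_0^\eta\in C_c^\infty$ satisfying (1.5) with a uniform constant, and fields $E^\eta\in C([0,T];C_b^\infty)$ bounded by $C_0$, with the following properties. The corresponding solutions $f^\eta$ of (2.1) converge to $f$ in $C([0,T];L^1)$. Uniformly over all $\widetilde K$ satisfying (1.1),*
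$$\|E^\eta-\widetilde K*\rho_{f^\eta}\|_\infty\le C\|\widetilde K-K\|_1+o(1)\qquad(\eta\downarrow0).$$

*Proof.* Obtain $f_0^\eta$ by truncation, mollification and normalization. Obtain $E^\eta$ by mollifying $E_f$ in $x$. Lemma 2.1 bounds $\rho_f$ and $\rho_{f^\eta}$ uniformly in $L^\infty$. For $0<r\le1$ and any $\widetilde K$ satisfying (1.1),
$$\|\widetilde K*g\|_\infty\le Cr^{d-s-1}\|g\|_\infty+Cr^{-s-1}\|g\|_1.\tag{5.1}$$
Apply (5.1) with $\widetilde K=K$ to differences of $\rho_f$ in time and space. Since $\rho_f\in C([0,T];L^1)$, this shows that $E_f$ is uniformly continuous, so $E^\eta\to E_f$ uniformly. Lemma 2.1 then gives $f^\eta\to f$ in $C([0,T];L^1)$. Finally,
$$E^\eta-\widetilde K*\rho_{f^\eta}=(E^\eta-E_f)+(K-\widetilde K)*\rho_f+\widetilde K*(\rho_f-\rho_{f^\eta}).$$
The middle term is bounded by $C\|\widetilde K-K\|_1$, and the last tends to zero by (5.1). ∎
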